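\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tr}{\operatorname{tr}}

\title{Monotone Polygons, Few Triangulations, and Sparse Plane Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every planar point set in general position has at least a Catalan number of triangulated monotone polygons, even if each reflex vertex halves the weight of a polygon.
The proof prescribes left and right degrees and uses Brouwer's fixed point theorem to find a pseudo-triangulation that nearly realizes them.

It follows that every set of $n$ points in general position has $\Omega(3.076^n)$ triangulations.
The best published bound is $\Omega(2.631^n)$, and the conjectured base is $\sqrt{12}\approx3.464$.

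Finally, by a separate argument, we show that $n$ points have $O(52.6^n)$ crossing-free spanning trees and $O(58.6^n)$ crossing-free forests.
The previous bounds were $O(88.77^n)$ and $O(145.948^n)$.
\end{abstract}

\section{Introduction}

\paragraph{Monotone Polygons.}
Let $A$ consist of $N\ge3$ points with distinct $x$-coordinates, no three on a line.
A \emph{monotone polygon on $A$} is a simple $x$-monotone polygon that has its vertices in $A$ and contains all of $A$.
For such a polygon $P$, let $r(P)$ be the number of its reflex vertices.
Let $\tr(P)$ be the number of triangulations of $P$ with vertex set exactly $A$.
We write $C_m=\frac1{m+1}\binom{2m}{m}$.

\begin{theorem}\label{thm:polygons}
The monotone polygons on any such set $A$ satisfy
\[
  \sum_P 2^{-r(P)}\,\tr(P)\;\ge\;C_{N-2}.
\]
\end{theorem}

Equality holds in convex position, where there is only one polygon.
It also holds for a triangle with one interior point, where the sum is $1+\frac12+\frac12$.

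Wettstein~\cite{W16} encodes a crossing-free graph by its vertical visibility relations, hoping to bound the number of such graphs from above.
The obstacle is that one code can have many embeddings on the same point set.
For lower bounds this does no harm, since one only needs each code to have \emph{some} embedding.
Our codes record the numbers of edges to the left and to the right of each point.
We search for an embedding by varying how many edges pass vertically below each point.

\paragraph{Few Triangulations.}
Aichholzer, Hurtado and Noy~\cite{AHN04} conjectured that the \emph{double circle} has the fewest triangulations among all sets of $n$ points in general position.
Up to a polynomial factor, it has $\sqrt{12}^{\,n}$ of them.
The best published lower bound is $\Omega(2.631^n)$, due to Aichholzer et al.~\cite{AAHPSV16}.

If triangulations may leave interior points unused, then the minimum is $C_{n-2}$.
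This was proved by Kupavskii, Volostnov and Yarovikov~\cite{KVY21} and extended to regular triangulations by Fern\'andez and Santos~\cite{FS21}.
Like these authors, we view the points from a hull vertex and describe monotone paths by the sides on which they pass the points.
Our triangulations, however, must use every point.

\begin{theorem}\label{thm:lower}
Every set of $n\ge4$ points, no three on a line, has at least
\[
  \frac{C_{n-3}}{1.3^{\,n-2}}=\Theta\bigl(n^{-3/2}\gamma^n\bigr)
\]
triangulations, where $\gamma=40/13\approx3.0769$.
\end{theorem}

We prove Theorem~\ref{thm:polygons} in Section~\ref{sec:strands} and Theorem~\ref{thm:lower} in Section~\ref{sec:pockets}.
We fall short of the conjecture, and at the end of Section~\ref{sec:pockets} we indicate where the argument loses.

\paragraph{Sparse Plane Graphs.}
In Section~\ref{sec:sparse} we turn to upper bounds.
Gabrielsson, Sheffer and Sober\'on~\cite{GSS26} recently proved that $n$ points have $O((300/11)^n)$ triangulations and $O(145.948^n)$ crossing-free forests.
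Ma, Sheffer, Ta\c{s}k\i n and Wu~\cite{MSTW26} then obtained the bound $O(88.77^n)$ for crossing-free spanning trees.

\begin{theorem}\label{thm:upper}
Every set of $n$ points in the plane has $O(52.6^n)$ crossing-free spanning trees.
It has $O(58.6^n)$ crossing-free graphs with at most $n$ edges, and hence $O(58.6^n)$ crossing-free forests.
\end{theorem}

The proof uses one result from each of \cite{GSS26} and \cite{MSTW26}.
The new step transfers an upper bound from dense graphs to sparse graphs.
We do not improve the upper bounds for perfect matchings or triangulations that motivated~\cite{W16}.

\section{Taut Strands}\label{sec:strands}

Label the points of $A$ as $p_1,\dots,p_N$ from left to right, and call $p_2,\dots,p_{N-1}$ the \emph{inner} points.
A crossing-free graph on $A$ is \emph{monotone} if every point except $p_1$ has an edge to the left and every point except $p_N$ has an edge to the right.
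Such a graph is connected, and its bounded faces are simple $x$-monotone polygons.
Its unbounded face is delimited by a lower and an upper path from $p_1$ to $p_N$.

Each inner point has an \emph{upper angle} and a \emph{lower angle}, which contain the upward and the downward direction, respectively.
An angle is \emph{outer} if it belongs to the unbounded face.
A \emph{pseudo-triangle} is a simple polygon with exactly three convex angles.

\begin{definition}
Assign a sign $\varepsilon_v\in\{+1,-1\}$ to each inner point $p_v$.
A monotone graph is \emph{$\varepsilon$-admissible} if the following holds at every inner point $p_v$.
\begin{itemize}
\item If $\varepsilon_v=+1$, then the upper angle is outer or the lower angle is reflex.
\item If $\varepsilon_v=-1$, then the lower angle is outer or the upper angle is reflex.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:edges}
An $\varepsilon$-admissible graph $G$ has at most $2N-3$ edges.
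If it has exactly $2N-3$ edges, then the following statements hold.
\begin{enumerate}
\item[(i)] The outer boundary of $G$ is a monotone polygon $P$ on $A$.
\item[(ii)] All bounded faces are pseudo-triangles. Their reflex angles occur exactly at the points in the interior of $P$.
\item[(iii)] The graph $G$ determines $\varepsilon_v$ whenever $p_v$ is an interior point or a reflex vertex of $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G$ have $E$ edges, and thus $2E$ angles and $E-N+1$ bounded faces.
Mark the outer angles at $p_1$ and $p_N$.
At each inner point, mark one outer or reflex angle provided by admissibility.
Every bounded face has at least three convex angles, and none of them is marked.
Hence $2E-N\ge3(E-N+1)$, that is, $E\le2N-3$.

In the case of equality, every bounded face has exactly three convex angles, and every unmarked angle is a convex angle of a bounded face.
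So each point has exactly one angle that is outer or reflex.
In particular, the lower and upper paths meet only in their endpoints.
This gives (i) and (ii).

At an interior point of $P$, the sign tells which angle is reflex.
A reflex vertex of $P$ has no reflex angle in $G$, so its sign tells which angle is outer.
This gives (iii).
\end{proof}

The next lemma is the main step.
The count of degree sequences in its proof is a discrete form of the fact that the root polytope has Catalan volume, see \cite{GGP97,P09}.

\begin{lemma}\label{lem:catalan}
For every $\varepsilon$ there are at least $C_{N-2}$ graphs that are $\varepsilon$-admissible and have $2N-3$ edges.
\end{lemma}
\begin{proof}
Fix $A$ and $\varepsilon$, and let $L$ be a large integer.
Constants in $O(\cdot)$ may depend on $N$ but not on $L$.

A \emph{flow} consists of positive integers $a_2,\dots,a_N$ and $b_1,\dots,b_{N-1}$ such that $\sum a_v=\sum b_v=L$ and
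\[
  h_v:=(b_1+\dots+b_{v-1})-(a_2+\dots+a_v)\ge0\qquad(1<v<N).
\]
The proper partial sums of the two sequences are two $(N-2)$-subsets of $\{1,\dots,L-1\}$.
If these subsets are disjoint, then the inequalities say that they interleave as the opening and closing brackets of a balanced bracket expression.
Hence the number of flows is at least
\begin{equation}\label{eq:flows}
  C_{N-2}\binom{L-1}{2N-4}.
\end{equation}
We will assign an admissible graph to each flow.

\paragraph{From flows to strands.}
Fix a flow and integer \emph{heights} $0\le z_v\le h_v$ for the inner points.
Sweep from left to right and maintain a list of \emph{strands}, ordered from bottom to top.
At $p_1$, start $b_1$ strands.
On reaching an inner point $p_v$, the list has $h_v+a_v$ entries.
The lowest $z_v$ of them are declared to pass \emph{below} $p_v$.
The next $a_v$ end at $p_v$ and are replaced by $b_v$ new strands that start there.
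The remaining ones are declared to pass \emph{above} $p_v$.
At $p_N$ all strands end.

Draw each strand as the shortest $x$-monotone path between its endpoints that obeys its declarations weakly, so that touching a point is allowed.
This path bends only at points of $A$, and by general position it bends at every point it passes through.
The bend is a \emph{valley} (the slope increases) if the strand is declared to pass below the point.
It is a \emph{peak} if the strand is declared to pass above it.

We claim that if $s$ is lower than $s'$ in the list, then $s\le s'$ as functions on their common $x$-range.
This holds at both ends of the range, since at each end one of the two strands starts or ends, and the other one does the same or passes on the correct side.
Suppose that $s-s'$ has a positive maximum.
At the leftmost maximizer, either $s$ has a peak or $s'$ has a valley, say at $p_v$.
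In the first case both strands are declared to pass above $p_v$, and in the second case both are declared to pass below it.
Either way $s\le s'$ there, a contradiction.

The strands therefore form a crossing-free multigraph $H(z)$, whose underlying simple graph is monotone.
If some strand has a valley at $p_v$, then so does the lowest strand through $p_v$, and the lower angle at $p_v$ is reflex.
Likewise, a peak makes the upper angle reflex.
Thus valleys and peaks never occur at the same point.

Let $c_v(z)$ be the number of valleys minus the number of peaks at an inner point $p_v$.
Then
\begin{equation}\label{eq:degrees}
  \text{$p_v$ has left degree $a_v+|c_v(z)|$ and right degree $b_v+|c_v(z)|$ in $H(z)$.}
\end{equation}
If $z_v=0$, then the lower angle at $p_v$ is outer and $c_v(z)\le0$.
If $z_v=h_v$, then the upper angle is outer and $c_v(z)\ge0$.

\paragraph{Choosing the heights.}
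Increasing one height $z_v$ by $1$ only changes how the pieces to the left and to the right of $p_v$ are connected.
Three strands are affected: the lowest one ending at $p_v$, the lowest one starting there, and the lowest one declared to pass above it.
They are replaced by three other strands, so every $c_u$ changes by at most $6$.

Extend $c$ to the box $Q=\prod_v[0,h_v]$ by multilinear interpolation.
On each unit cell, every $c_u$ varies by at most $K:=6N$.
Put $t_v=\varepsilon_v(K+1)$.
Consider the map that sends $z\in Q$ to the point of $Q$ nearest to $z+t-c(z)$.
By Brouwer's theorem it has a fixed point $z^*$.
For every $v$, one of the following holds:
\[
  c_v(z^*)=t_v;\qquad
  z^*_v=0\ \text{ and }\ c_v(z^*)>t_v;\qquad
  z^*_v=h_v\ \text{ and }\ c_v(z^*)<t_v.
\]
Let $z$ be obtained by rounding all coordinates of $z^*$ down, so that $|c_v(z)-c_v(z^*)|\le K$.

If $\varepsilon_v=+1$, we get $c_v(z)\ge1$ or $z_v=h_v$.
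If $\varepsilon_v=-1$, we get $c_v(z)\le-1$ or $z_v=0$.
So the simple graph underlying $H(z)$ is $\varepsilon$-admissible, and we assign it to the flow.
Moreover, in all three cases
\begin{equation}\label{eq:bounded}
  |c_v(z)|\le2K+1.
\end{equation}
In the second case this uses $c_v(z)\le0$, and in the third it uses $c_v(z)\ge0$.

\paragraph{From graphs to flows.}
We bound the number of flows to which a given graph $G$ is assigned.
Let $B$ be the bipartite graph with the $2N-2$ nodes $1^+,\dots,(N-1)^+$ and $2^-,\dots,N^-$ that has an edge $u^+v^-$ for each edge $p_up_v$ of $G$ with $u<v$.
It has no isolated node.
By \eqref{eq:degrees} and \eqref{eq:bounded}, the multiplicities in $H(z)$ are positive weights on the edges of $B$.
Their sum is $b_v+O(1)$ at node $v^+$ and $a_v+O(1)$ at node $v^-$.

Suppose that $B$ is disconnected, and let $X$ be a component.
Then $\sum_{v^+\in X}b_v-\sum_{v^-\in X}a_v=O(1)$.
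Since $X$ contains some but not all of the nodes $v^+$, only $O(L^{2N-5})$ flows satisfy this condition.

Suppose that $B$ is connected.
By Lemma~\ref{lem:edges}, it has exactly $2N-3$ edges and is a tree.
So there are unique edge weights whose sums at the nodes are exactly the numbers $b_v$ and $a_v$.
These weights are integers, they depend linearly on the node sums, and they add up to $L$.
They differ from the multiplicities in $H(z)$ by $O(1)$ and are therefore bounded below by a constant.
As they determine the flow, $G$ is assigned to at most $\binom{L+O(1)}{2N-4}$ flows.

The number of graphs on $A$ does not depend on $L$.
Comparing with \eqref{eq:flows} and letting $L\to\infty$ proves the lemma.
\end{proof}

Randall, Rote, Santos and Snoeyink~\cite{RRSS01} showed that a set with $i$ interior points has at most $3^i$ times as many pointed pseudo-triangulations as triangulations.
We follow their idea, and monotonicity lowers the factor from $3$ to $2$.

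\begin{lemma}\label{lem:complete}
Let $P$ be a monotone polygon on $A$ with $i$ points in its interior.
At most $2^i\tr(P)$ monotone graphs with outer boundary $P$ have property (ii) of Lemma~\ref{lem:edges}.
\end{lemma}
\begin{proof}
Let $U$ be a set of interior points.
Let $\mathcal G(U)$ consist of the monotone graphs with outer boundary $P$ whose bounded faces are pseudo-triangles with reflex angles exactly at $U$.
Then $|\mathcal G(\emptyset)|=\tr(P)$.
It suffices to show that $|\mathcal G(U)|\le2|\mathcal G(U\setminus\{p\})|$ for $p\in U$.

Take $G\in\mathcal G(U)$ and the face in which $p$ is reflex.
Let $e$ be the first segment of the shortest path in this face from $p$ to the opposite convex corner.
It is a standard fact (see \cite{RRSS01,RSS08}) that $e$ cuts the face into two pseudo-triangles and cuts the reflex angle at $p$ into two convex angles, while all other reflex vertices remain reflex.
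Thus $G+e\in\mathcal G(U\setminus\{p\})$.

Conversely, given $G+e$, there are at most two candidates for $e$.
Indeed, the two angles next to $e$ at $p$ add up to more than $\pi$, so any two candidates are next to a common angle.
If $p$ has degree at least $4$, this allows at most two candidates.
If $p$ has degree $3$, then one of its edges is the only edge to the left or the only edge to the right.
That edge is not a candidate, because $G$ is monotone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polygons}]
Count the pairs $(\varepsilon,G)$ in which $G$ is $\varepsilon$-admissible and has $2N-3$ edges.
By Lemma~\ref{lem:catalan}, there are at least $2^{N-2}C_{N-2}$ such pairs.

Now fix a monotone polygon $P$ with $i$ interior points.
By Lemmas~\ref{lem:edges} and~\ref{lem:complete}, it is the outer boundary of at most $2^i\tr(P)$ of the graphs.
By Lemma~\ref{lem:edges}(iii), each of them occurs with at most $2^{N-2-i-r(P)}$ sign vectors.
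Summing over $P$ gives the theorem.
\end{proof}

\section{From Polygons to Triangulations}\label{sec:pockets}

We now complete triangulated polygons to triangulations and bound the weight that any one triangulation receives.
For a possibly empty rooted binary tree $R$, let
\[
  f(R)=\sum_{R'}2^{-\ell(R')}.
\]
Here $R'$ runs over the empty tree and all subtrees that contain the root, and $\ell(R')$ is the number of nodes of $R'$ without a child in $R'$.

\begin{lemma}\label{lem:trees}
If $R$ has $k$ nodes, then $f(R)\le1.3^{k+1}-\delta$, where $\delta=0.094$.
\end{lemma}
\begin{proof}
The empty tree has $f=1$.
If the root of $R$ has the two subtrees $R_1$ and $R_2$, then
\[
  f(R)=1+\tfrac12+\bigl(f(R_1)f(R_2)-1\bigr)=\tfrac12+f(R_1)f(R_2).
\]
For $k=0,\dots,7$, the resulting maxima are
\[
  1,\quad1.5,\quad2,\quad2.75,\quad3.5,\quad4.625,\quad6,\quad8.0625,
\]
and they satisfy the claim.
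For $k\ge8$, put $X_j=1.3^{|R_j|+1}$.
Then $X_1X_2=1.3^{k+1}$ and $X_1+X_2\ge2\cdot1.3^{4.5}>6.5$.
By induction,
\[
  f(R)\le\tfrac12+(X_1-\delta)(X_2-\delta)\le X_1X_2+\tfrac12-6.5\,\delta+\delta^2\le X_1X_2-\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $S$ be the point set and $o$ a vertex of its convex hull.
Apply a projective transformation that sends a line touching the hull only in $o$ to infinity, with $o$ becoming the upward vertical direction.
Crossings are preserved, and segments ending in $o$ become upward rays.
The remaining $N=n-1$ points have distinct $x$-coordinates and form a set $A$ as in Theorem~\ref{thm:polygons}.

Consider a monotone polygon $P$ on $A$ together with one of its triangulations.
Join $o$ to all vertices of the upper chain of $P$.
The lower chain contains all vertices of the lower hull of $A$.
Between the lower chain and each edge of the lower hull lies a possibly empty \emph{pocket}.
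Triangulating all pockets in some fixed way yields a triangulation $T$ of $S$.
We give the triangulated polygon the weight $2^{-r(P)}$ and claim that every $T$ receives total weight at most $1.3^{N-1}$.

The upper chain is determined by $T$, since it consists of the neighbors of $o$.
To recover the lower chain, we define a binary tree $R(e)$ for each edge $e=p_ip_k$ of $T$ with $i<k$.
If the triangle above $e$ has a third vertex $p_j$ with $i<j<k$, then this triangle is the root of $R(e)$, and its subtrees are $R(p_ip_j)$ and $R(p_jp_k)$.
Otherwise $R(e)$ is empty.
Note that $R(e)$ has at most $k-i-1$ nodes.

The pocket over a lower hull edge $e$ is bounded by $e$ and a monotone chain.
So its triangles form a subtree $R'$ of $R(e)$ that is empty or contains the root.
The top vertex of each leaf of $R'$ is a reflex vertex of $P$, and different leaves give different vertices.
Together with $T$, these subtrees determine $P$ and its triangulation.
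By Lemma~\ref{lem:trees}, the weight received by $T$ is therefore at most
\[
  \prod_{e=p_ip_k}f(R(e))\le\prod_{e=p_ip_k}1.3^{k-i}=1.3^{N-1},
\]
where $e$ runs over the lower hull.
The total weight is at least $C_{N-2}$ by Theorem~\ref{thm:polygons}, and the theorem follows.
\end{proof}

The conjectured bound would require the base $2/\sqrt3\approx1.155$ in place of $1.3$.
Complete binary trees show that the base in Lemma~\ref{lem:trees} cannot be lowered to $1.298$.
So a proof along these lines would have to bound the received weight on average, or sharpen Lemma~\ref{lem:complete}.

\section{Sparse Plane Graphs}\label{sec:sparse}

Let $S$ be a set of $n$ points, and let $S^+$ consist of $S$ and the corners of a triangle that has $S$ in its interior.
A small perturbation keeps crossing-free graphs crossing-free.
We may thus assume that $S^+$ has no three collinear and no four cocircular points.

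Let $\mathcal P_S$ be the set of crossing-free graphs on $S^+$ that contain the three sides of the triangle.
We let $|G|$ count the other edges of $G$, so that a triangulation has $|T|=3n$.
Let $I(T)$ be the set of edges of $T$ that are flippable but not locally Delaunay.
Every $G\in\mathcal P_S$ has a unique \emph{constrained Delaunay triangulation}, that is, a unique triangulation $T$ with $I(T)\subseteq G\subseteq T$ \cite{LL86}.
For $0<q\le1$, define
\[
  W_S(q)=\sum_Tq^{|I(T)|},\qquad d_S(q)=\frac{q\,W_S'(q)}{W_S(q)}.
\]
For $q<1$ we also write $\lambda=q/(1-q)$ and $u=\ln(1+\lambda)$.
Grouping graphs by their constrained Delaunay triangulations gives
\begin{equation}\label{eq:partition}
  Z_S(\lambda):=\sum_{G\in\mathcal P_S}\lambda^{|G|}=(1+\lambda)^{3n}\,W_S(q).
\end{equation}

The following lemma is a weighted form of the method of counting isolated vertices, due to Razen and Welzl~\cite{RW11} and developed by Sharir and Sheffer~\cite{SS13}.

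\begin{lemma}\label{lem:delete}
If $n\ge1$ and $q<1$, then some $p\in S$ satisfies
\[
  \ln W_S(q)-\ln W_{S\setminus\{p\}}(q)\le3u+\frac{2u}{\lambda}\cdot\frac{d_S(q)}{n}.
\]
\end{lemma}
\begin{proof}
Choose $G\in\mathcal P_S$ with probability proportional to $\lambda^{|G|}$.
Its constrained Delaunay triangulation is $T$ with probability proportional to $q^{|I(T)|}$.
Given $T$, each of the $3n-|I(T)|$ optional edges is present with probability $q$.
Hence $\mathbb E|G|=3nq+(1-q)d_S(q)$.
Choose a point $p\in S$ whose expected degree is at most $2\,\mathbb E|G|/n$.

Let $k$ be the number of vertices visible from $p$ in $G-p$.
Given $G-p$, each of the $k$ possible edges at $p$ is present independently with probability $q$.
So the expected degree of $p$ is $q\,\mathbb Ek$, and therefore $\mathbb Ek\le6+2d_S(q)/(\lambda n)$.
By Jensen's inequality,
\[
  \frac{Z_{S\setminus\{p\}}(\lambda)}{Z_S(\lambda)}=\Pr[\,p\text{ is isolated}\,]=\mathbb E\,e^{-uk}\ge e^{-u\,\mathbb Ek}.
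\]
Now apply \eqref{eq:partition}.
\end{proof}

In a smallest set with large $W_S(q)$, Lemma~\ref{lem:delete} forces $d_S(q)$ to be large.
But then $W_S$ grows quickly with $q$.
This allows us to pass bounds from larger to smaller values of $q$.

\begin{lemma}\label{lem:transfer}
Let $0<q<q'\le1$ and $c\ge1$, and suppose that $W_S(q')\le c\,e^{\eta'|S|}$ for all $S$.
If
\begin{equation}\label{eq:condition}
  \eta\ge3u+\frac{2u}{\lambda}\cdot\frac{\eta'-\eta}{\ln(q'/q)},
\end{equation}
where $\lambda$ and $u$ belong to $q$, then $W_S(q)\le c\,e^{\eta|S|}$ for all $S$.
\end{lemma}
\begin{proof}
Let $S$ be a counterexample of minimum size $n$.
Since $W_\emptyset=1$, we have $n\ge1$.
The function $\ln W_S$ is convex in $\ln q$, and its derivative with respect to $\ln q$ is $d_S(q)$.
Hence
\[
  d_S(q)\le\frac{\ln W_S(q')-\ln W_S(q)}{\ln(q'/q)}<\frac{(\eta'-\eta)\,n}{\ln(q'/q)}.
\]
By Lemma~\ref{lem:delete} and \eqref{eq:condition}, some $p$ satisfies $W_S(q)<e^\eta\,W_{S\setminus\{p\}}(q)\le c\,e^{\eta n}$, a contradiction.
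\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By \cite[Theorem 1.2]{GSS26}, a set of $n$ points has $O((300/11)^n)$ triangulations.
Thus $W_S(1)\le c\,e^{3.306n}$ for an absolute constant $c\ge1$.
We apply Lemma~\ref{lem:transfer} twice, with the following parameters.
\begin{center}
\begin{tabular}{ccccc}
$q'$ & $\eta'$ & $q$ & $\eta$ & right side of \eqref{eq:condition}\\ \hline
$1$ & $3.306$ & $1/4$ & $2.218$ & $2.2177\ldots$\\
$1/4$ & $2.218$ & $1/6$ & $1.914$ & $1.9139\ldots$
\end{tabular}
\end{center}
We obtain $W_S(1/6)\le c\,e^{1.914n}$.

Adding the three sides to a crossing-free graph on $S$ with at most $n$ edges gives a member of $\mathcal P_S$ with $|G|\le n$.
By \eqref{eq:partition} with $\lambda=1/5$, the number of such graphs is at most
\[
  5^nZ_S(1/5)=\bigl(5\cdot1.2^3\bigr)^n\,W_S(1/6)=O(58.6^n).
\]

Every crossing-free spanning tree on $S$ extends to one on $S^+$, and distinct trees have distinct extensions.
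Ma et al.\ \cite[Lemma 3.1 and equation (2)]{MSTW26} prove the following bound.
Fix $D>0$ and put $\mu=D\,e^{2/D-13/12}$.
Then a set of $m$ points, with no three collinear and no four cocircular, has
\[
  O\Bigl(e^{4m/D}\,\mu^m\sum_T\mu^{-|I(T)|}\Bigr)
\]
crossing-free spanning trees, where $T$ runs over its triangulations.
We apply this to $S^+$ with $D=15.6$.
Then $\mu>6$ and $e^{4/D}\mu<7.757$, so the number of trees is
\[
  O\bigl(7.757^n\,W_S(1/6)\bigr)=O\bigl((7.757\,e^{1.914})^n\bigr)=O(52.6^n).\qedhere
\]
\end{proof}

\end{document}
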